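\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{{\em Proof}. }
\newcommand{\qed}{~$\Box$\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\cal F}}
\newcommand{\HH}{{\cal H}}
\newcommand{\GG}{{\cal G}}
\newcommand{\CC}{{\cal C}}
\newcommand{\cinf}{C^\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}

\title{Topological rigidity of Riemannian foliations\\
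with perfect structural algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A continuous action, or local action, of a connected Lie group with perfect Lie
algebra is shown to be smooth as soon as a dense set of its elements acts by
diffeomorphisms. Hence a smooth foliation of a closed manifold which is
homeomorphic to a Riemannian foliation with perfect structural algebra is itself
Riemannian, and the homeomorphism is transversely smooth if the leaves are dense.
No Diophantine or smallness condition is required. It also follows that, on a
closed manifold with finite fundamental group, every minimal equicontinuous group
of diffeomorphisms preserves a smooth Riemannian metric.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $\F$ be a smooth foliation of a closed connected manifold $M$, and $\HH$ its
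holonomy pseudogroup on a complete transversal $T$. Throughout, smooth means
$\cinf$. The foliation is {\em Riemannian} if $\HH$ preserves a smooth metric on
$T$. We call it {\em topologically Riemannian} if the topological manifold $T$
has some smooth structure, possibly not the given one, and a Riemannian metric
for which $\HH$ is a complete pseudogroup of local isometries. This second
structure will be denoted by $T_0$. Completeness means that any two points have
neighborhoods $V$ and $V'$ such that every germ of $\HH$ with source in $V$ and
target in $V'$ extends to an element of $\HH$ defined on $V$. For instance, $\F$
is topologically Riemannian if a homeomorphism takes its leaves to those of a
Riemannian foliation. The purpose of this paper is to show that, for a large
class of foliations, the two notions coincide.

The difference between them matters. The analysis of Riemannian foliations uses
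the smoothness of the transverse metric in an essential way. This is the case for
the theorem of J.A.~\'Alvarez L\'opez and Y.A.~Kordyukov \cite{AK} that leafwise
heat flow converges in the $\cinf$ topology, and these authors raise the question
of extending it to other foliations. On the other hand, E.~Ghys \cite{GhysE}
proposed equicontinuity as a qualitative substitute for the invariant metric, and
\'Alvarez L\'opez and A.~Candel \cite{AC} characterized in such terms the
topologically Riemannian foliations with dense leaves. Their result says nothing
about the given smooth structure. Indeed V.I.~Arnold \cite{Arnold} found analytic
diffeomorphisms of the circle whose conjugacy with an irrational rotation is
singular, and their suspensions are topologically Riemannian but not Riemannian.
On the circle, smoothness of the conjugacy is obtained from a Diophantine
condition by the theorem of M.~Herman and J.-C.~Yoccoz \cite{Herman},
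\cite{Yoccoz}. We shall see that this difficulty is confined to the solvable
quotient of the transverse symmetry group.

The main result is about actions. Let $G$ be a connected Lie group with Lie
algebra $\fg$. The last term $\fp$ of the derived series of $\fg$ will be called
its {\em perfect core}, and $P$ will denote the corresponding connected Lie
subgroup. So $\fg/\fp$ is the largest solvable quotient of $\fg$, and $\fp=\fg$
just when $\fg$ is {\em perfect}, that is, $[\fg,\fg]=\fg$. Semisimple algebras
are perfect. A {\em continuous local action} of $G$ is a continuous map
$U\times V\to\R^q$, $(g,x)\mapsto gx$, where $U$ is a symmetric open neighborhood
of $e$ in $G$ and $V$ an open neighborhood of $0$ in $\R^q$, such that $ex=x$,
and $g(hx)=(gh)x$ whenever $g,h,gh\in U$ and $x,hx\in V$. The next theorem is
proved in Section~\ref{sec:general}.

\begin{thm}\label{t:general}
Consider a continuous local action of $G$. Suppose that $x\mapsto gx$ is a smooth
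local diffeomorphism on $V$ for all $g$ in some dense subset $\Lambda\subset U$.
Then $(g,x)\mapsto gx$ is smooth on a neighborhood of $(e,0)$ in $P\times V$.
\end{thm}

By the classical theorem of S.~Bochner and D.~Montgomery \cite{BM}, \cite{MZ}, a
continuous action of a Lie group is smooth if {\em every} element acts by a
diffeomorphism. For perfect groups, ``every'' can thus be weakened to a dense
set, which may be countable (Section~\ref{sec:groups}).

\begin{cor}\label{c:global}
Let $G$ act continuously on a smooth manifold, with a dense set of elements
acting by diffeomorphisms. Then $P$ acts smoothly. In particular the whole action
is smooth if $\fg$ is perfect. If $G$ is compact or simply connected and $\fg$ is
not perfect, then $G$ has such an action on the circle which is not smooth.
\end{cor}

Now let $\F$ be topologically Riemannian. By the theory of P.~Molino and E.~Salem
\cite{Molino}, \cite{Salem}, the closure of $\HH$ is described by a locally
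constant sheaf $\CC$ of Killing fields on $T_0$. Its stalk $\fg$ is the
{\em structural algebra} of $\F$. In Section~\ref{sec:foliations} we apply
Theorem~\ref{t:general} to the local actions defined by $\CC$, and get the
following.

\begin{thm}\label{t:foliations}
Let $\F$ be a smooth, topologically Riemannian foliation of a closed connected
manifold, with structural algebra $\fg$.
\begin{itemize}
\item[$($i$)$] If $\fg$ is perfect, then $\F$ is Riemannian.
\item[$($ii$)$] If the vector fields in the perfect core of $\fg$ span every
tangent space of $T_0$, then the smooth structures $T$ and $T_0$ are equal, and
so $\F$ is Riemannian. This is the case if $\fg$ is perfect and the leaves are
dense.
\end{itemize}
\end{thm}

Thus, if a Riemannian foliation has dense leaves and perfect structural algebra,
any homeomorphism between it and any other smooth foliation is a transverse
diffeomorphism. Examples are the suspensions of dense finitely generated
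subgroups of compact connected semisimple groups, and the two foliations of a
compact irreducible quotient of the product of two hyperbolic planes. For a Lie
foliation with dense leaves, the hypothesis is the vanishing of the term
$E_2^{1,0}\cong H^1(\fg)$ of its spectral sequence. The hypothesis on $\fg$ can
also be replaced by one on $M$ (Section~\ref{sec:Betti}).

\begin{cor}\label{c:Betti}
Suppose that every finite cover of $M$ has first Betti number zero. Then every
smooth, topologically Riemannian foliation of $M$ with dense leaves is
Riemannian.
\end{cor}

The results of \cite{AK} now become available under topological hypotheses. We
record this immediate consequence.

\begin{cor}\label{c:heat}
Let $\F$ satisfy the hypotheses of either part of Theorem~\ref{t:foliations}, or
of Corollary~\ref{c:Betti}. Let $\Delta_\F$ be the Laplacian of any metric on the
leaves that is smooth on $M$. Then $e^{-t\Delta_\F}\alpha$ converges in the
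$\cinf$ topology as $t\to\infty$ for each smooth leafwise form $\alpha$, and the
space of these forms is $\ker\Delta_\F\oplus\overline{{\rm im}\,\Delta_\F}$.
Moreover the term $E_2$ of the spectral sequence of $\F$ has finite dimension.
\end{cor}

For groups of diffeomorphisms we obtain, in Section~\ref{sec:groups}, a
counterpart of the Herman--Yoccoz theorem in every dimension.

\begin{cor}\label{c:homogeneous}
Let $H\subset G$ be a closed subgroup such that $P$ is transitive on $G/H$. Let
$N$ be a smooth manifold and $\psi:N\to G/H$ a homeomorphism. If
$\psi^{-1}g\psi$ is a diffeomorphism for a dense set of $g\in G$, then $\psi$ is
a diffeomorphism.
\end{cor}

For example, a homeomorphism of $S^n$, $n\geq2$, is smooth if it conjugates some
diffeomorphisms to rotations that generate a dense subgroup of $SO(n+1)$. The
rotations may be as Liouville as we like. The next statement does not mention any
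model.

\begin{cor}\label{c:equicontinuous}
Let $N$ be a closed connected manifold with finite fundamental group. Every
equicontinuous group of diffeomorphisms of $N$ with dense orbits preserves a
smooth Riemannian metric.
\end{cor}

The closest earlier results that we know in higher dimension are perturbative, or
need a rigid group. D.~Dolgopyat and R.~Krikorian \cite{DK} linearize small
perturbations, with zero Lyapunov exponents, of dense groups of rotations of even
dimensional spheres, and J.~DeWitt \cite{DeWitt} extends this to isotropic
manifolds. D.~Fisher and G.~Margulis \cite{FM} treat small perturbations of
isometric actions of groups with property~(T). A.~Brown, Fisher and S.~Hurtado
\cite{BFH} get invariant metrics from subexponential growth of derivatives by
using strong property~(T). For the rigidity of conjugacies between locally
nondiscrete analytic groups on the circle, see \cite{ER}. Here the
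diffeomorphisms can be far from isometries, and the group can be free.

The idea of the proof is as follows. Along words that stay in a small part of
$G$, derivatives grow subexponentially, while the number of elements grows
exponentially. Hence two different elements have almost the same $1$-jet, and
their quotient is close to the identity on a tiny ball. A comparison of these two
growth rates is also used in \cite{HKR}, and the local growth of dense subgroups
was studied in \cite{Carriere} and \cite{BG07}. We then fix the ball and take
iterated commutators. They converge rapidly to the identity, as in Ghys' version
of the Zassenhaus lemma \cite{Ghys93}. Arranged as in the Solovay--Kitaev
algorithm \cite{DN}, they express every small element of a simple quotient of $G$
as a product that converges in the $\cinf$ topology. Finally we pass from the
simple quotients to $P$ by an algebraic induction.

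Nothing is proved here about the action of $\fg/\fp$. That part of the problem
contains the global linearization of diffeomorphisms of tori, and Arnold's
examples show that it needs further hypotheses.

The following notation will be used. The open ball of radius $r$ about $0$ in
$\R^q$ is $B_r$, and $[g,h]=ghg^{-1}h^{-1}$. The inverse of $\exp$ near the
identity of a Lie group is $\log$. Norms of derivatives are supremum norms unless
a point is indicated.

\section{The general result}\label{sec:general}

We prove Theorem~\ref{t:general}. Two groups of known results are needed, and we
begin by stating them.

\begin{prop}\label{p:free}
Let $S$ be a connected Lie group with simple Lie algebra $\fs$.
\begin{itemize}
\item[$($i$)$] {\rm (\cite[Theorem~2.1]{BG03})} There is a neighborhood of $e$ in
$S$ such that any elements in it whose logarithms span $\fs$ generate a dense
subgroup.
\item[$($ii$)$] {\rm (E.~Breuillard \cite{Breuillard08}, \cite{Breuillard11})}
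There is an integer $n_0=n_0(d)$ with the following property. If
$\Sigma\subset GL(d,\R)$ is finite, symmetric, contains the identity and
generates a group that is not virtually solvable, then $\Sigma^{n_0}$ contains
two elements that freely generate a free group.
\end{itemize}
\end{prop}

\begin{prop}\label{p:ergodic}
Let $\tau$ be a continuous map of a compact metric space $Y$ to itself.
\begin{itemize}
\item[$($i$)$] {\rm (S.J.~Schreiber \cite{Schreiber})} If continuous functions
$\phi_n$ on $Y$ satisfy $\phi_{m+n}\leq\phi_m+\phi_n\circ\tau^m$, then
$\lim\frac1n\max\phi_n$ is the supremum of $\lim\frac1n\int\phi_n\,d\nu$ over the
ergodic invariant probability measures $\nu$.
\item[$($ii$)$] {\rm (D.~Ruelle \cite[Theorem~5.1]{Ruelle})} Let
$F_\omega:\overline{B_\delta}\to\R^q$ depend continuously on $\omega\in Y$ in the
$C^2$ topology, with $F_\omega(0)=0$ and $DF_\omega(0)$ invertible. Suppose that
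the cocycle $DF_\omega(0)$ has a negative Lyapunov exponent for some ergodic
$\nu$. Then, for $\nu$-almost every $\omega$, there is $v\neq0$ whose iterates
$F_{\tau^{n-1}\omega}\circ\dots\circ F_\omega(v)$ stay in $\overline{B_\delta}$
and tend to $0$.
\end{itemize}
\end{prop}

We can assume that $G$ is simply connected. A continuous right inverse of a local
diffeomorphism is smooth. So, after shrinking $U$ and $V$, we can also assume
that $\Lambda$ is symmetric and contains $e$. Fix a closed ball $V_0\subset V$
about $0$, and compact symmetric neighborhoods $C$ and $C_1$ of $e$, with $C$
contained in a coordinate chart, such that
$$
C^2\subset U\;,\quad CV_0\subset V\;,\quad C_1^4\subset C\;,\quad
C_1^3\,0\subset{\rm int}\,V_0\;.
$$

Let $\Sigma\subset\Lambda\cap C$ be finite and symmetric, with $e\in\Sigma$. A
{\em chain} of length $n$ is a sequence $g_0,\dots,g_n$ in $C$ such that
$g_i=s_ig_{i-1}$ with $s_i\in\Sigma$. Given $x\in V_0$, the points $x_i=g_ix$
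satisfy $x_i=s_ix_{i-1}$. Near $x_0$, the map $f_i=s_i\circ\dots\circ s_1$ is
smooth and coincides with the action of $g_ig_0^{-1}$. For any composition of
smooth maps and any $r\geq2$, the chain rule gives
\begin{equation}\label{e:chain}
D^rf_n=\sum_{i=1}^nD(s_n\circ\dots\circ s_{i+1})\,Q_i\;,
\end{equation}
where $Q_i$ is a universal polynomial in $D^2s_i,\dots,D^rs_i$ and
$Df_{i-1},\dots,D^{r-1}f_{i-1}$. For $r=2$ we have
$Q_i=D^2s_i(Df_{i-1},Df_{i-1})$.

\begin{lem}\label{l:subexponential}
For each $r\geq1$ we have $\|D^rf_n(x_0)\|\leq e^{o(n)}$, uniformly over the
chains of length $n$ and the points $x\in V_0$.
\end{lem}

\p Let $Y$ be the compact space of pairs $\omega$ formed by an infinite chain and
a point $x\in V_0$, and let $\tau$ shift the chain and keep $x$. Every finite
chain can be continued indefinitely because $e\in\Sigma$. Choose $\delta>0$ so
that the closed $\delta$-neighborhood $V_1$ of $CV_0$ is contained in $V$, and
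set
$$
F_\omega(v)=s_1(x_0+v)-x_1\;,\qquad \phi_n(\omega)=\log\|Df_n(x_0)^{-1}\|\;.
$$

Suppose that $\lim\frac1n\max\phi_n>0$. By Proposition~\ref{p:ergodic}(i), some
ergodic measure has a negative Lyapunov exponent. By part~(ii), there are
$\omega$ and $y_0\neq x_0$ such that the points $y_i=s_iy_{i-1}$ stay in $V_1$
and $|y_i-x_i|\to0$. But
$$
y_0=(g_0g_i^{-1})\,y_i\;,\qquad x_0=(g_0g_i^{-1})\,x_i\;,
$$
and the action is uniformly continuous on $C^2\times V_1$. Hence $y_0=x_0$, a
contradiction.

So $\|Df_n(x_0)^{-1}\|\leq e^{o(n)}$. Reversing the chains gives the case $r=1$,
and the other cases follow from (\ref{e:chain}) by induction on $r$.\qed

Until the end of the proof of Proposition~\ref{p:simple}, fix a surjective
homomorphism $\pi:G\to S$ onto a Lie group with simple Lie algebra $\fs$, and let
$d=\dim\fs$.

\begin{lem}\label{l:growth}
We can choose $\Sigma$ and $c>0$ so that, for infinitely many $n$, there are at
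least $e^{cn}$ chains of length $n$ which start at $e$, stay in $C_1$, and have
end points with different images by $\pi$.
\end{lem}

\p Let $\Omega$ be an open neighborhood of $e$ with
$\Omega\Omega\Omega^{-1}\subset C_1$, and normalize the left Haar measure so that
$\Omega$ has measure one. Let $\Omega'\subset\Omega$ be a neighborhood of $e$
such that $g\Omega\cap\Omega$ has measure at least $9/10$ for all $g\in\Omega'$.
Since $\Lambda$ is dense, Proposition~\ref{p:free}(i) lets us choose $\Sigma$ so
that $\Sigma^{n_0}\subset\Omega'$ and $\pi(\Sigma)$ generates a dense subgroup of
$S$. The image of this subgroup by $\Ad$ is not virtually solvable. So there are
$a,b\in\Sigma^{n_0}$ such that $\pi(a)$ and $\pi(b)$ freely generate a free
group.

Let $t_1,t_2,\dots$ be independent and uniformly distributed in
$\{a^{\pm1},b^{\pm1}\}$. Let $E$ be the compression to $L^2(\Omega)$ of the
average of the left translations by these four elements. It is selfadjoint and
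$\langle E1,1\rangle\geq9/10$. By the spectral theorem and Jensen's inequality,
for even $n$ we get
$$
(9/10)^n\leq\langle E^n1,1\rangle
=\int_\Omega{\rm Prob}\,(t_i\cdots t_1g\in\Omega\mbox{ for all }i\leq n)\,dg\;.
$$
Thus, with probability at least $(9/10)^n$, all the products $t_i\cdots t_1$ with
$i\leq n$ lie in $\Omega\Omega^{-1}$. Writing each $t_i$ as a product of $n_0$
elements of $\Sigma$, we then have a chain of length $n_0n$ in $C_1$. By Kesten's
computation for the free group \cite{Kesten}, each value of $\pi(t_n\cdots t_1)$
has probability at most $(\sqrt3/2)^n$. The result follows because
$\sqrt3/2<9/10$.\qed

By density and analyticity, there is a finite set $\Theta\subset\Lambda\cap C_1$
such that the operators $\Ad\pi(\gamma)$, $\gamma\in\Theta$, have the same linear
span as $\Ad(S)$. Since $\fs$ is simple, the vectors $\Ad\pi(\gamma)X$ span $\fs$
for every nonzero $X\in\fs$. Add the elements of $\Theta$ and their inverses to
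$\Sigma$.

\begin{lem}\label{l:pigeonhole}
There are sequences $u_n\to e$ in $G$ and $\rho_n\downarrow0$, with
$\pi(u_n)\neq e$, such that for every $\gamma\in\Theta$ the maps
$$
x\mapsto\rho_n^{-1}\,(\gamma u_n\gamma^{-1})(\rho_nx)
$$
are smooth on $B_3$ and converge there to the identity in the $C^2$ norm.
\end{lem}

\p Let $w$ and $\bar w$ be end points of the chains of Lemma~\ref{l:growth}, and
write $w_\gamma=\gamma w\gamma^{-1}$. As $C_1^4\subset C$, the elements
$w_\gamma$, $\bar w_\gamma^{-1}$ and $\bar w_\gamma^{-1}w_\gamma$ are end points
of chains of length at most $2n+2$ starting at $e$. So they act smoothly on
$V_0$, with $C^2$ norms at most $e^{o(n)}$ by Lemma~\ref{l:subexponential}.

Assign to $w$ its coordinates in $G$ together with $w_\gamma(0)$ and
$Dw_\gamma(0)$ for all $\gamma\in\Theta$. We get at least $e^{cn}$ points in a
ball of radius $e^{o(n)}$ of a Euclidean space of fixed dimension. Hence there is
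$\kappa>0$ such that, for the large values of $n$ given by Lemma~\ref{l:growth},
two of these points are at distance less than $e^{-4\kappa n}$. Let them come
from $w$ and $\bar w$, and set $u_n=\bar w^{-1}w$. Then $u_n\to e$ and
$\pi(u_n)\neq e$.

Near $0$, the element $a=\gamma u_n\gamma^{-1}$ acts as
$\bar w_\gamma^{-1}\circ w_\gamma$. Both $w_\gamma(0)$ and $\bar w_\gamma(0)$ lie
in the ball $V_0$. Comparing with $\bar w_\gamma^{-1}\circ\bar w_\gamma=\id$ by
the mean value theorem, we get
$$
|a(0)|+\|Da(0)-\id\|\leq e^{-3\kappa n}
$$
for large $n$. Since $\|D^2a\|\leq e^{o(n)}$ on $V_0$, it suffices to take
$\rho_n=e^{-\kappa n}$.\qed

We now build words in the conjugates of one of these elements. Fix a Euclidean
norm on $\fs$ and an orthonormal basis $e_1,\dots,e_d$. A family $(Y_\alpha)$ in
$\fs$ will be called {\em $k$-spanning} if it has at most $k$ members, all of
norm at most $k$, and every unit vector is a linear combination of them with
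coefficients in $[-k,k]$. Because $[\fs,\fs]=\fs$, and by compactness, we can fix
$0<\beta\leq1\leq k$ so that all of the following families are $k$-spanning:
\begin{equation}\label{e:families}
\big(\Ad\pi(\gamma)X\big)_{\gamma\in\Theta}\;,\qquad(e'_i)_i\;,\qquad
\big([e'_i,e''_j]+Z_{ij}\big)_{i,j}\;.
\end{equation}
Here $|X|=1$, and $|e'_i-e_i|$, $|e''_j-e_j|$ and $|Z_{ij}|$ are at most $\beta$.

Let $(Y_\alpha)$ be $k$-spanning and $b\geq1$, and let $t>0$ be small enough in
terms of $k$ and $b$. If $|X|\leq bt$, then there is a product $y$ of at most
$k(kb+1)$ factors $\exp(\pm tY_\alpha)$ such that
\begin{equation}\label{e:rounding}
|\log y-X|\leq2k^2t\;,\qquad\left|\log\left(\exp(X)\,y^{-1}\right)\right|
\leq2k^2t\;.
\end{equation}
Indeed, write $X=t\sum c_\alpha Y_\alpha$ with $|c_\alpha|\leq kb$, and use the
integer parts of the $c_\alpha$ as exponents. The error of this rounding is at
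most $k^2t$, and the Campbell--Hausdorff formula adds an error $O(t^2)$.

Set $R=2k^2/\beta$ and $\ell=k(kR+1)$. An {\em $r$-frame} will be a $d$-tuple
$(\exp(re'_i))_i$ in $S$ with $|e'_i-e_i|\leq\beta$.

\begin{lem}\label{l:frames}
Let $u\in G$ be close enough to $e$, with $\pi(u)\neq e$. Then there are
$0<\theta<1$ and words $w_{m,i}$, for $m\geq1$ and $1\leq i\leq d$, in the
letters $(\gamma u\gamma^{-1})^{\pm1}$, $\gamma\in\Theta$, such that:
\begin{itemize}
\item[$($i$)$] $(\pi(w_{m,i}))_i$ is an $r_m$-frame, where $r_m=\theta^m/R$.
\item[$($ii$)$] Each $w_{1,i}$ has length at most $\ell$.
\item[$($iii$)$] For $m\geq2$, each $w_{m,i}$ is a product of at most $\ell$
commutators $[w_{m',i'},w_{m'',i''}]^{\pm1}$, where $m'=\lfloor m/2\rfloor$ and
$m''=\lceil m/2\rceil$.
\end{itemize}
\end{lem}

\p Taking $X=Rte_i$ in (\ref{e:rounding}), we see that products of at most $\ell$
factors $\exp(\pm tY_\alpha)$ give an $Rt$-frame. Apply this to the first family
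in (\ref{e:families}) with $t=|\log\pi(u)|$. We obtain the words $w_{1,i}$, with
$\theta=R^2t$, which is as small as desired. For $m\geq2$ use the formula
$$
\log\,[\exp(re'_i),\exp(r'e''_j)]=rr'\big([e'_i,e''_j]+O(r+r')\big)
$$
and the third family, with $t=r_{m'}r_{m''}$. Then $Rt=r_m$.\qed

Take $u=u_n$ from Lemma~\ref{l:pigeonhole}, with $n$ large, and rescale the
coordinates by $\rho_n$. Fix a smooth function $\chi$, compactly supported in
$B_3$ and equal to one on $B_2$. For $a=\gamma u\gamma^{-1}$ let
$\hat a=\id+\chi\cdot(a-\id)$. This is a compactly supported diffeomorphism of
$\R^q$. Both $\hat a$ and $\hat a^{-1}$ are as close to the identity in the $C^2$
norm as we wish, and on $B_1$ they coincide with $a$ and $a^{-1}$. In this way
every word $w$ defines an element of $G$, also denoted by $w$, and a
diffeomorphism $\hat w$ of $\R^q$. Fix a right invariant Riemannian distance on
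$G$, and set
$$
|w|=\dist(w,e)+\|\hat w-\id\|_{C^0}\;,\qquad
\lambda(w)=\log\max\left\{\|D\hat w\|,\|D(\hat w^{-1})\|\right\}\;.
$$
Both quantities are subadditive and unchanged by inversion. Fix
$0<\eta\leq1/4$ so that $U$ contains the closed ball of radius $\eta$ about $e$.

\begin{lem}\label{l:summable}
If $n$ is large enough, then $w_{m,i}^{\pm1}$ belongs to $U$ and acts on
$B_{1/2}$ as $\hat w_{m,i}^{\pm1}$. Moreover, for every $r$,
$$
\sum_{m,i}\left(|w_{m,i}|+\left\|\hat w_{m,i}^{\pm1}-\id\right\|_{C^r}\right)
<\infty\;.
$$
\end{lem}

\p Let $W_j$ be the set of words $w_{m,i}^{\pm1}$ with $2^j\leq m\leq2^{j+1}$.
Each word of $W_{j+1}$ is a product of at most $\ell$ commutators of words of
$W_j$. So the words of $W_j$ have length at most $\ell_j=\ell(4\ell)^{j+1}$. Let
$\eps>0$ be small, in a way that will not depend on $u$, and put
$\eps_j=\eps^{(5/4)^j}$. Take $n$ so large that $\|D^2(\hat a^{\pm1})\|\leq1$ for
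all the letters, and $|w|+\lambda(w)\leq\eps$ for all words of length at most
$\ell_0$. We prove by induction on $j$ that every $w\in W_j$ satisfies
\begin{equation}\label{e:induction}
|w|\leq\eps_j\;,\qquad|v|+\lambda(v)\leq\eta
\quad\mbox{for each initial or final segment $v$ of $w$}\;.
\end{equation}

This is clear for $j=0$. Suppose that it holds up to $j$, and let $w\in W_i$ with
$i\leq j$. By (\ref{e:chain}) we have
$\|D^2\hat w\|\leq e^{3\eta}\ell_i\leq3\ell_i$. Landau's inequality
$\|Df\|^2\leq4\|f\|_{C^0}\|D^2f\|$, applied to $f=\hat w^{\pm1}-\id$, gives
\begin{equation}\label{e:C1}
\|D\hat w-\id\|\leq4\sqrt{\ell_i\eps_i}\;,\qquad
\lambda(w)\leq4\sqrt{\ell_i\eps_i}\;.
\end{equation}
For diffeomorphisms $f$ and $g$ of $\R^q$ we have
\begin{align*}
\|[f,g]-\id\|_{C^0}&=\|f\circ g-g\circ f\|_{C^0}\\
&\leq\|Df-\id\|\,\|g-\id\|_{C^0}+\|Dg-\id\|\,\|f-\id\|_{C^0}\;,
\end{align*}
and near $e$ in $G$ we have $\dist([g,h],e)\leq c_0\dist(g,e)\dist(h,e)$ for some
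constant $c_0$. Hence every $w\in W_{j+1}$ satisfies
$$
|w|\leq\ell\left(8\sqrt{\ell_j}\,\eps_j^{3/2}+c_0\eps_j^2\right)
\leq\eps_j^{5/4}=\eps_{j+1}\;.
$$
The second inequality holds for all $j$ when $\eps$ is small, because $\ell_j$
grows only exponentially. An initial or final segment $v$ of $w$ is a product of
at most $4\ell$ words of each $W_i$, $i\leq j$, and one word of length at most
$\ell_0$. So, by (\ref{e:C1}),
$$
|v|+\lambda(v)\leq\eps+4\ell\sum_{i=0}^\infty
\left(\eps_i+4\sqrt{\ell_i\eps_i}\right)\leq\eta
$$
for small $\eps$. This completes the induction.

By (\ref{e:induction}), when the letters of $w\in W_j$ are applied in turn to a
point of $B_{1/2}$, the point stays in $B_1$ and the partial products stay in
$U$. This gives the first assertion. Also $\lambda(v)\leq2\eta$ for every subword
$v$ of $w$. Therefore (\ref{e:chain}) shows, by induction on $r$, that
$\|D^r\hat w\|$ is bounded by a polynomial in $\ell_j$, which depends on $r$ and
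on the fixed letters. The interpolation inequality
$\|f\|_{C^r}^2\leq c_r\|f\|_{C^0}\|f\|_{C^{2r}}$ then bounds
$\|\hat w-\id\|_{C^r}$ by $\eps_j^{1/2}$ times a polynomial in $\ell_j$. The
series converges because $W_j$ has at most $2d(2^j+1)$ elements.\qed

From now on $n$ is fixed, and the size of the ball will not matter. Let $Z$ be a
manifold with base point $z_0$. A germ of a map $f:(Z,z_0)\to(G,e)$ will be
called {\em regular} if there is a ball $B$ about $0$ such that $f(z)$ acts
smoothly on $B$ for all $z$ near $z_0$, and
$$
f(z)\to e\ \mbox{ in }G\;,\qquad f(z)|_B\to\id\ \mbox{ in }\cinf(B,\R^q)
$$
as $z\to z_0$. No continuity is required at other points. By shrinking the ball,
we see that regularity is preserved by the following operations:
\begin{itemize}
\item pointwise products and inverses;
\item composition on the right with a germ that preserves base points and is
continuous at the base point; and
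\item conjugation by a fixed element of $G$ that acts as a local diffeomorphism
on some ball $B'$ about $0$, provided it is close enough to $e$ in terms of $B$
and $B'$.
\end{itemize}

\begin{prop}\label{p:simple}
There is a regular germ $f:(S,e)\to(G,e)$ with $\pi\circ f=\id$.
\end{prop}

\p Suppose that $|\log s|\leq2k^2r_m$, with $m$ large. Apply (\ref{e:rounding})
to the second family in (\ref{e:families}), with $t=r_{m+1}$ and
$b=2k^2/\theta$. We get a product $p_{m+1}$ of at most $k(kb+1)$ words
$w_{m+1,i}^{\pm1}$ such that
$$
\left|\log\left(s\,\pi(p_{m+1})^{-1}\right)\right|\leq2k^2r_{m+1}\;.
$$
Repeating this step gives $s=\lim_j\pi(p_j\cdots p_{m+1})$. Write the infinite
product $\cdots p_{m+2}\,p_{m+1}$ as $\cdots v_2v_1$, where each factor is some
$w_{j,i}^{\pm1}$ with $j>m$. Each $j$ occurs at most $k(kb+1)$ times. So, by
Lemma~\ref{l:summable}, the sums
$$
\sum_l|v_l|\;,\qquad\sum_l\|\hat v_l-\id\|_{C^r}
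$$
are finite, and tend to zero as $m\to\infty$, uniformly in $s$. In particular
$v_l\cdots v_1$ converges to some $g\in G$ with $\pi(g)=s$.

Let $h_l=\hat v_l\circ\dots\circ\hat v_1$. As long as
$\|h_{l-1}-\id\|_{C^r}\leq1$, we have
$$
\|h_l-h_{l-1}\|_{C^r}=\|(\hat v_l-\id)\circ h_{l-1}\|_{C^r}
\leq c'_r\,\|\hat v_l-\id\|_{C^r}\;.
$$
Thus, if $m$ is large in terms of $r$, then $h_l$ converges in $C^r$, and its
limit $h$ tends to the identity in $C^r$ as $m\to\infty$. For fixed $m$ and
arbitrary $r$, the same argument applies after removing finitely many factors. So
$h$ is smooth. When $\sum|v_l|\leq\eta$, the product $v_l\cdots v_1$ acts on
$B_{1/4}$ as $h_l$, and therefore $g$ acts there as $h$, by continuity of the
action. Define $f(e)=e$, and $f(s)=g$ for $s\neq e$ by using the largest possible
$m$.\qed

It remains to pass from the simple quotients to $P$. Let $Q$ be a quotient of $G$
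by a connected normal Lie subgroup, and let $\fq$ be its Lie algebra. Then $Q$ is
simply connected, and each ideal $\fl\subset\fq$ corresponds to a closed
connected normal subgroup $L$. We say that a germ with values in $Q$ {\em lifts}
if it is the projection of a regular germ, and that $\fl$ {\em lifts} if the germ
at $e$ of the inclusion $L\to Q$ does.

\begin{lem}\label{l:ideal}
Suppose that some smooth germs with values in $(L,e)$ lift, and that the images
of their differentials at the base points generate $\fl$ as an ideal of $\fq$.
Then $\fl$ lifts.
\end{lem}

\p We can assume that there are finitely many germs. Let $E\subset\fl$ be the sum
of the images of their differentials. The subspaces $\Ad(\gamma)E$, with
$\gamma\in\Lambda$ in any given neighborhood of $e$, span $\fl$. Indeed, by
density their span contains $\Ad(g)E$ for all $g$ near $e$, and hence all the
iterated brackets of elements of $\fq$ with $E$. So a finite product, in
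independent variables, of conjugates of the given germs by such elements $\gamma$
is a submersion to $L$, and it lifts. Compose it with a local section.\qed

\begin{prop}\label{p:core}
For every $Q$ as above, the perfect core of $\fq$ lifts.
\end{prop}

\p We use induction on $\dim Q$. In this proof, $\fp$ and $P$ refer to $Q$. The
case $\fq=0$ is trivial, and the case of simple $\fq$ is
Proposition~\ref{p:simple}. Otherwise choose a minimal nonzero ideal $\fa$,
taking it abelian if $\fq$ is not semisimple, and let $A$ be the corresponding
subgroup. Write $\bar g$ for the image of $g$ in $Q/A$. The image $\bar P$ of $P$
corresponds to the perfect core of $\fq/\fa$. So, by induction, there is a germ
$\sigma:(\bar P,e)\to(Q,e)$ which lifts and satisfies
$$
\sigma(\bar g)^{-1}g\in A\qquad\mbox{for $g\in P$ near $e$}\;.
$$

Suppose first that $[\fp,\fa]=0$. Then $A$ is abelian and commutes with $P$, and
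therefore $[g,h]=[\sigma(\bar g),\sigma(\bar h)]$ for $g,h\in P$ near $e$. Thus
the smooth germ $g\mapsto[g,h]$ lifts for each fixed $h$ close enough to $e$. Its
differential is $\id-\Ad(h)$ on $\fp$. The images of these maps span
$[\fp,\fp]=\fp$, and Lemma~\ref{l:ideal} shows that $\fp$ lifts.

In the remaining case, $\fa=[\fp,\fa]\subset\fp$ by minimality. Since
$g=\sigma(\bar g)\cdot\sigma(\bar g)^{-1}g$, it is enough to prove that $\fa$
lifts. If $\fq$ is semisimple, then $Q=A\times Q'$ with $\fa$ simple. In that
case Proposition~\ref{p:simple} gives another germ that lifts,
$$
\sigma':(A,e)\to(Q,e)\;,\qquad\sigma'(g)=(g,l(g))\;.
$$
There are two possibilities for $\sigma$.

Assume that $\sigma$ is a local homomorphism. Being continuous at $e$, it is
continuous near $e$, and hence smooth. Let $\fl$ be the ideal generated by the
image of its differential. Then $\sigma$ has values in $L$, and so $\fl$ lifts by
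Lemma~\ref{l:ideal}. Moreover $\fl+\fa=\fp$. If $\fa\subset\fl$ we are done. If
not, then $\fl\cap\fa=0$, and thus $\fa=[\fp,\fa]=[\fa,\fa]$. Hence $\fq$ is
semisimple and $L=Q'$. Then the germ $g\mapsto l(g)$ lifts, and so does
$g\mapsto\sigma'(g)\,l(g)^{-1}=g$ on $A$.

Assume finally that $\sigma$ is not a local homomorphism. The germ
$$
(\bar g,\bar h)\mapsto\sigma(\bar g)\,\sigma(\bar h)\,\sigma(\bar g\bar h)^{-1}
$$
lifts, has values in $A$, and takes values $z\neq e$ arbitrarily near the base
point. These values are projections of elements of $G$ that tend to $e$ and act
as local diffeomorphisms on a common ball. So we can fix one of them, close to
$e$, for which the germs $[\sigma,z]$ and, in the semisimple case, $[\sigma',z]$
lift. If $\fa$ is abelian, then $[\sigma(\bar g),z]=[g,z]$ is a smooth function
of $g\in P$ with values in $A$. Its differential $X\mapsto[X,\log z]$ is not
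zero, because the centralizer of $\fp$ in $\fa$ is an ideal properly contained in
$\fa$. If $\fa$ is simple, then $[\sigma'(g),z]=[g,z]$ is a smooth function of
$g\in A$ with values in $A$, and its differential is $\id-\Ad(z)\neq0$. In both
cases $\fa$ lifts, by minimality and Lemma~\ref{l:ideal}.\qed

{\em Proof of Theorem~\ref{t:general}}. By Proposition~\ref{p:core} with $Q=G$,
the elements of $P$ near $e$ act smoothly on a common ball $B$, and
$g\mapsto g|_B$ is continuous at $e$ for the $\cinf$ topology. Writing
$g'=(g'g^{-1})g$ and shrinking $B$, we see that it is continuous on a
neighborhood of $e$. We finish with the averaging argument of Bochner and
Montgomery. Let $dg$ be a right Haar measure on $P$, let $\varphi\geq0$ be a
smooth function of integral one supported close to $e$, and set
$$
F(x)=\int_P\varphi(g)\,gx\,dg\;.
$$
Then $F$ is smooth, and it is a diffeomorphism near $0$ if the support is small
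enough. For $(h,x)$ near $(e,0)$,
$$
F(hx)=\int_P\varphi(gh^{-1})\,gx\,dg\;.
$$
The right hand side is smooth in $(h,x)$, and hence so is $hx$.\qed

\begin{rem}\label{rem:transitive}
Suppose in addition that the local action of $P$ is smooth for a second smooth
structure, for which $g\mapsto g0$ is a submersion at $e$. Then the two
structures agree near $0$. Indeed, a local section of this submersion shows that
the identity map from the second structure to the first one is smooth. It has
constant rank near $0$ by equivariance. Being a homeomorphism, it must be a local
diffeomorphism.
\end{rem}

\begin{rem}
Lemma~\ref{l:subexponential} also holds in Arnold's examples. What fails there is
the exponential growth in Lemma~\ref{l:growth}, and the use of commutators to
reach all small scales in Lemma~\ref{l:frames}. No lower bound for $\theta$ was
needed above, and this is why no Diophantine condition appears.
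\end{rem}

\section{Case of holonomy pseudogroups}\label{sec:foliations}

Here we prove Theorem~\ref{t:foliations}. We use the following description of a
complete pseudogroup $\HH$ of local isometries of $T_0$ (\cite{Salem} and
Appendix~D of \cite{Molino}).
\begin{itemize}
\item There is a complete pseudogroup $\overline\HH$ of local isometries whose
set of $1$-jets is the closure of the set of $1$-jets of $\HH$.
\item The vector fields whose local flows belong to $\overline\HH$ form a locally
constant sheaf $\CC$ of finite dimensional Lie algebras.
\item The elements of $\overline\HH$ close to the identity are the time one maps
of the local sections of $\CC$ close to zero.
\item The orbits of $\overline\HH$ are the orbit closures of $\HH$. They are
submanifolds whose tangent spaces are spanned by $\CC$.
\end{itemize}

Let $G$ be the simply connected group with Lie algebra $\fg$. Near any $x\in T$,
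the sheaf $\CC$ integrates to a local action $U\times V\to T_0$ of $G$. Take $V$
connected and small enough for the extension property in the definition of
completeness, with $V'=V$, and take $U$ small. In a chart of the original smooth
structure $T$, this is a continuous local action.

Let $\Lambda$ be the set of $g\in U$ that act on $V$ as elements of $\HH$. They
are local diffeomorphisms for the original structure, because $\F$ is smooth. To
see that $\Lambda$ is dense, let $g\in U$, and take $h_n\in\HH$ whose $1$-jets at
$x$ converge to that of $g$. By completeness we can suppose that the $h_n$ are
defined on $V$. Near $x$ we have $h_n=g\exp X_n$ with $X_n\to0$ in $\fg$. This
equality holds on all of $V$, since both sides are isometries and $V$ is
connected. So $g\exp X_n\in\Lambda$ for large $n$.

Theorem~\ref{t:general} now shows that the local action of $P$ is smooth near
$(e,x)$ for the original structure, at every point $x$. Part~(ii) follows from
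Remark~\ref{rem:transitive} and, for its last assertion, from the description of
the orbit closures.

For part~(i), assume that $\fg$ is perfect. Any germ of $\overline\HH$ can be
written as $g\circ h$, where $h\in\HH$, and $g$ belongs to the local action
around the target and is arbitrarily close to $e$. Hence $\overline\HH$ consists
of local diffeomorphisms of $T$.

Let $\GG$ be the groupoid of germs of $\overline\HH$, with the topology of their
$1$-jets on $T_0$. It is closed in the space of linear isometries between tangent
spaces of $T_0$. So the map $\GG\to T\times T$ given by source and target is
proper. A neighborhood of the germ of $h\in\overline\HH$ at $x$ is parametrized
by
$$
(g,x')\mapsto\mbox{the germ of $g\circ h$ at $x'$}\;,
$$
with $(g,x')$ near $(e,x)$. In these charts, the changes of coordinates, the
product and the inversion are given by the operations of $G$, by automorphisms of
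$G$ induced by $\overline\HH$, and by the maps $(g,x')\mapsto g\,h(x')$. We have
seen that the latter are smooth for the original structure. Thus $\GG$ is a
proper Lie groupoid over $T$, and the derivatives of the germs define a smooth
representation of $\GG$ on the tangent bundle of $T$.

We conclude with the usual averaging over a proper groupoid. Let $\GG_x$ be the
set of germs with source $x$. By right translation of a smooth positive density
along the units, we get a smooth right invariant family of densities $\mu_x$ on
the manifolds $\GG_x$. Since $M$ is compact, there is a compactly supported
smooth function $\varphi\geq0$ on $T$ which is positive somewhere on each orbit.
Given any smooth metric $|\cdot|$ on $T$, define
$$
\|v\|^2=\int_{\GG_x}\varphi(h(x))\,|Dh(v)|^2\,d\mu_x(h)
$$
for tangent vectors $v$ at $x$. This is positive definite, smooth by properness,
and invariant under $\HH$ by right invariance. So $\F$ is Riemannian.\qed

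\begin{rem}
In part~$($i$)$, the structures $T$ and $T_0$ may differ if the leaves are not
dense. For the foliation of $M\times S^1$ by the leaves of $\F$ in each
$M\times\{t\}$, any homeomorphism of $S^1$ can be used to change the second one.
\end{rem}

\section{Case of groups of diffeomorphisms}\label{sec:groups}

{\em Proof of Corollary~\ref{c:global}}. Let $N$ be the manifold. By
Theorem~\ref{t:general}, the action of $P$ is smooth on a neighborhood of
$\{e\}\times N$. So each $X\in\fp$ defines a smooth vector field on $N$, whose
integral curves are $t\mapsto\exp(tX)x$. Hence all the one parameter subgroups of
$P$ act smoothly. They generate $P$ and provide coordinates near $e$, and
therefore $P$ acts smoothly.

Now let $G$ be compact or simply connected, with $\fg$ not perfect. Then there is
a continuous surjective homomorphism $\xi:G\to\R/\Z$. Let $R_t$ be the rotation
by $t$. By \cite{Arnold}, there are an irrational $\alpha$ and a homeomorphism
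$h$ of the circle, not a diffeomorphism, such that $h^{-1}R_\alpha h$ is a smooth
diffeomorphism. Let $g\in G$ act by $h^{-1}R_{\xi(g)}h$. The dense subgroup
$\xi^{-1}(\Z\alpha)$ acts by diffeomorphisms. If the action were smooth, then $h$
would be a diffeomorphism, by the argument of Remark~\ref{rem:transitive}.\qed

Corollary~\ref{c:homogeneous} follows by applying Corollary~\ref{c:global} and
Remark~\ref{rem:transitive} to the action of $G$ on $N$ given by
$\psi^{-1}g\psi$.\medskip

{\em Proof of Corollary~\ref{c:equicontinuous}}. Let $K$ be the closure of the
given group $\Gamma$ in the homeomorphism group of $N$. It is compact by
equicontinuity, and transitive because the orbits of $\Gamma$ are dense. A
compact group that acts effectively and transitively on a manifold is a Lie group
\cite{MZ}. Its identity component $G$ is transitive since $N$ is connected. So
$N$ is homeomorphic to some $G/H$. Moreover $\Gamma\cap G$ is dense in $G$.

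Here $P=[G,G]$, and $G/H$ fibers over the torus $G/PH$ with connected fibers. As
$\pi_1(N)$ is finite, this torus is a point, which means that $P$ is transitive.
By Corollary~\ref{c:homogeneous}, the smooth structure of $N$ is the one it has
as a homogeneous space of $G$, or equivalently of $K$. Thus $K$ acts smoothly,
and we can average any metric over $K$.\qed

\section{Application to manifolds with vanishing first Betti numbers}
\label{sec:Betti}

To prove Corollary~\ref{c:Betti}, we check the hypothesis of
Theorem~\ref{t:foliations}(ii). Since the leaves are dense, $\CC$ spans all the
tangent spaces of $T_0$. Being invariant under $\HH$, it defines a local system
on $M$, with a monodromy homomorphism $\pi_1(M)\to{\rm Aut}(\fg)$. Let
$\fr=\fg/\fp$.

\begin{lem}\label{l:monodromy}
The monodromy on $\fr$ has finite image, and $\fr$ is abelian.
\end{lem}

\p The monodromy along a loop is a composite of maps induced by elements of $\HH$
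and continuations along short paths in $T$. The ends of a short path are related
by an element of the local action of $G$, whose effect on $\CC$ differs from
continuation by an inner automorphism. So, up to inner automorphisms, the
monodromy is induced by the isotropy group of $\GG$ at the base point. This is a
compact Lie group whose identity component acts by inner automorphisms. Since
$\fr$ is solvable, it follows that the image of $\pi_1(M)$ in ${\rm Aut}(\fr)$ is
virtually solvable.

An infinite, finitely generated, virtually solvable group has a subgroup of
finite index with infinite abelianization. Hence the image is finite, by the
hypothesis on $M$. It contains the action of $\Ad(\gamma)$ on $\fr$ for every
$\gamma\in\Lambda$, as is seen by closing up in $V$ a leafwise path with holonomy
$\gamma$. Since $\Lambda$ is dense near $e$, the adjoint action of $G$ on $\fr$
is trivial.\qed

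Pass to a connected finite cover $M'$ on which the monodromy on $\fr$ is trivial.
Let $\fh_x\subset\fg$ consist of the vector fields that vanish at $x$. Because
$\fh_{gx}=\Ad(g)\fh_x$, the image of $\fh_x$ in $\fr$ is the same at all points
of $M'$. We have to show that it is all of $\fr$.

If not, take a nonzero linear form $\xi$ on $\fr$ that vanishes on this image.
The formula $\omega(X)=\xi(X)$, for local sections $X$ of $\CC$, defines a
nowhere zero $1$-form on the local transversals of $M'$, with their structure
$T_0$. It is invariant under holonomy, and it is closed because $\xi$ vanishes on
brackets. Its local primitives define continuous open functions on the foliation
charts of $M'$, with locally constant differences. Since $H^1(M';\R)=0$, they can
be modified by constants so as to give a continuous open map $M'\to\R$. This is
impossible because $M'$ is compact.\qed

\end{document}
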